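# Hirzebruch–Zagier cycles of higher rank and the Tate conjecture over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a division algebra of degree $r\ge 2$ over a real quadratic function field, with an involution of the second kind. The associated Hilbert-type modular varieties are smooth, projective and of dimension $2r-2$. We attach a cycle of middle dimension to each Hermitian element of $D$, and express intersection numbers of these cycles through periods of automorphic forms on $D^\times$. We deduce the Tate conjecture for these varieties, and the equality of numerical and homological equivalence, in every rank and every characteristic.

## 1. Introduction

A Hilbert modular surface carries curves indexed by Hermitian matrices. They are twisted forms of the Hecke correspondences on the square of the modular curve, and Hirzebruch and Zagier [HZ] wrote their intersection numbers as sums of class numbers. Harder, Langlands and Rapoport [HLR] showed that these curves and the Chern classes account for all Tate classes not attached to CM forms. The remaining classes were treated in [MR] and [Kl]. For Hilbert modular varieties of higher dimension, partial results are in [Ra] and [GH].

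Over function fields, Guo and Wei [GW] proved a Hirzebruch–Zagier formula in rank two. Ülkem and Wei [ÜW] took the first step in higher rank. For a division algebra $D$ of prime degree $r$ different from the characteristic, they computed the intersections of Hecke correspondences on the modular variety of $\mathcal D$-elliptic sheaves in terms of class numbers of imaginary orders. They observe that the theta series method used for $r=2$ does not seem to extend, and they expect a connection with automorphic forms on $D^\times$ to persist. In this paper we construct Hirzebruch–Zagier cycles in every rank, establish such a connection for them, and use it to find all algebraic classes on the ambient varieties.

Let $k$ be a global function field of characteristic $p$ with a fixed place $\infty$. Let $F/k$ be a separable quadratic extension with the same constant field, in which $\infty$ splits as $\infty_1\infty_2$. Let $D$ be a central division algebra over $F$ of degree $r\ge2$, split at $\infty_1$ and $\infty_2$, with an involution $*$ of the second kind relative to $F/k$. We view elements of $D$ as matrices through $D_{\infty_1}\cong M_r(k_\infty)$.

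Let $\Omega\subset\mathbb P^{r-1}$ be Drinfeld's symmetric space over $k_\infty$. The $k$-group $G=D^\times$ acts on $\Omega\times\Omega$ by
$$\gamma(z_1,z_2)=(\gamma z_1,\ (\gamma^*)^{-1}z_2).$$
For a compact open subgroup $K\subset G(\mathbb A_f)$ that is small in the sense of §3.1, put
$$X_K=D^\times\backslash\,\Omega\times\Omega\times G(\mathbb A_f)/K .$$
This is a smooth projective variety of dimension $2r-2$ with ample canonical bundle, and it has a model over $F$.

The canonical bundles of the two factors give divisor classes $\xi_1,\xi_2$. For $h\in D^\times$ with $h^*=h$ and $g\in G(\mathbb A_f)$, the subspace $\{(hz,z)\}\times\{g\}$ gives a cycle $Z(h,g)$ of dimension $r-1$. We call it a *Hirzebruch–Zagier cycle*. Our main result is the following.

**Theorem 1.1.** *Let $K$ be small and $\ell\neq p$.*

1. *The Tate conjecture holds for $X_K$. That is, for every finitely generated extension $L/F$ and every $j$, the map*
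$$\mathrm{CH}^j(X_{K,L})\otimes\mathbb Q_\ell\longrightarrow H^{2j}(X_{K,\bar L},\mathbb Q_\ell(j))^{\mathrm{Gal}(L^{\rm sep}/L)}$$
*is surjective.*
2. *The geometric cycle classes are spanned by the $Z(h,g)$ and the restrictions of the monomials $\xi_1^a\xi_2^b$ to connected components. Numerical and $\ell$-adic homological equivalence coincide.*
3. *The group of geometric $(r-1)$-cycles modulo numerical equivalence has rank*
$$r\,N_K+\sum_{\pi\in\mathcal A^{\rm bc}}\dim\pi_f^K,$$
*where:*
   - *$N_K$ is the number of geometric connected components of $X_K$;*
   - *$\mathcal A^{\rm bc}$ is the set of automorphic representations of $G(\mathbb A)$ that are Steinberg at $\infty_1,\infty_2$ and whose transfer to $\mathrm{GL}_r$ is a twist of a base change from $k$.*

**Remark 1.2.** An algebra $D$ as above exists for every $F$ and $r$: take invariants $\pm1/r$ at two conjugate finite places. The degree $r$ may be composite or divisible by $p$, and $p=2$ is allowed.

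The sum in (3) is unbounded as $K$ shrinks. To get a member of $\mathcal A^{\rm bc}$, base change a cuspidal representation of $\mathrm{GL}_r(\mathbb A)$ that is Steinberg at $\infty$ and below the ramified places of $D$.

We do not treat algebras without an involution. We also do not address the modularity of generating series of the $Z(h,g)$.

### 1.1. Outline of the proof of Theorem 1.1

We first identify $X_K$ with a fibre of Lafforgue's moduli space of shtukas for a division algebra, the fibre whose zero and pole are conjugate over $k$. The known cohomology of that space gives an upper bound for the number of Tate classes.

Next we count the intersection points of two Hirzebruch–Zagier cycles that meet transversally. As in [ÜW], these points come from imaginary extensions of $k$ of degree $r$. The count equals the geometric side of a relative trace formula, and hence a sum of products of periods (Theorem 4.2).

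To reach the upper bound we need enough nonzero periods. Let $U_h=\{u\in G: uhu^*=h\}$.

**Theorem 1.3** (Theorem 5.1). *Let $\pi$ be an automorphic representation of $G(\mathbb A)$ whose transfer to $\mathrm{GL}_r$ is cuspidal and $\mathrm{Gal}(F/k)$-invariant. Then $\pi$ has a nonzero period over some $U_h$.*

For the proof we take a pseudo-Eisenstein series on $\mathrm{GL}_2(D)$ that vanishes identically, and integrate it over a unitary group. After unfolding, one orbit contributes a nonzero Petersson product. The other orbits must cancel it, and their contributions are built from the periods in question.

**Remark 1.4.** The passage from periods to Tate classes follows the plan of [HLR]. For $\mathrm{GL}_r$ over number fields, Theorem 1.3 is a theorem of Jacquet [Ja], proved by comparing relative trace formulas; see also [FLO]. Periods of Eisenstein series were related to periods on Levi subgroups in [JLR] and [LR]. Matringe, Offen and Yang [MOY] use the Maass–Selberg relations on a doubled group to treat linear, twisted linear and Galois periods of inner forms. Our argument is of the same kind. It needs no local study of intertwining periods, because the periods we want occur on the open orbits.

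### 1.2. Content

Section 2 fixes notation. Section 3 describes $X_K$ and bounds its Tate classes. The intersection formula is proved in Section 4, and Theorem 1.3 in Section 5. Section 6 completes the proof of Theorem 1.1. Appendix A computes the sign of an intertwining operator.

## 2. Notation

Let $\mathbb F_q$ be the constant field of $k$, and $\mathbb A$, $\mathbb A_f$ its adeles and finite adeles. Let $\mathbb C_\infty$ be a completed algebraic closure of $k_\infty$. Write $c$ for the conjugation of $F/k$, and $\mathcal G_F\subset\mathcal G_k$ for the absolute Galois groups. Put
$$n=r-1,\qquad \theta(x)=(x^*)^{-1},\qquad \mathcal H=\{h\in D^\times:h^*=h\},\qquad \mathbf G=\mathrm{PGL}_r(k_\infty).$$
Since $D$ is a division algebra, $[U_h]=U_h(k)\backslash U_h(\mathbb A)$ is compact, and $G(k)\backslash G(\mathbb A)$ is compact modulo the centre. Let $\mathbf{Ram}$ be the set of places of $F$ where $D$ ramifies. The existence of $*$ implies that $c$ permutes $\mathbf{Ram}$ without fixed points.

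Suppose a place $v$ of $k$ splits into $w$ and $cw$, with $w\notin\mathbf{Ram}$. We identify $G(k_v)$ with $\mathrm{GL}_r(k_v)^2$ by $x\mapsto(x_w,\theta(x)_w)$, taking $w=\infty_1$ when $v=\infty$. Then
$$U_h(k_v)=\{(h_wxh_w^{-1},x):x\in \mathrm{GL}_r(k_v)\}.\tag{2.1}$$

Fix $\overline{\mathbb Q}_\ell\cong\mathbb C$. Cohomology is geometric and has coefficients in this field. Automorphic representations are irreducible and unitary.

We use the Jacquet–Langlands correspondence of [BR], which holds for every central division algebra of degree $r$ over $F$. It is a bijection $\pi\mapsto\Pi$ from automorphic representations onto those discrete representations of $\mathrm{GL}_r(\mathbb A_F)$ that are locally compatible with the algebra. It agrees with the local correspondence of [BHLS] at every place. As a space of functions, $\pi$ is determined by almost all of its local components.

Let $\mathcal A$ be the set of automorphic representations of $G(\mathbb A)$ whose components at $\infty_1,\infty_2$ are the Steinberg representation $\mathrm{St}$ of $\mathbf G$. For $\pi\in\mathcal A$ the transfer $\Pi$ is cuspidal, because it has a generic component. By [La02] it corresponds to an irreducible $r$-dimensional representation $\sigma_\pi$ of $\mathcal G_F$, pure of weight $0$, with regular unipotent monodromy at $\infty_1$.

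The subset $\mathcal A^{\rm bc}$ consists of those $\pi$ for which $\Pi\otimes\psi$ is $c$-invariant for some Hecke character $\psi$ of finite order. Equivalently, $\sigma_\pi\otimes\psi$ extends to $\mathcal G_k$.

## 3. The modular varieties and their cohomology

### 3.1. Construction

Put $\Lambda=F^\times\cap K$. For $g\in G(\mathbb A_f)$, the group $\Gamma_g=(D^\times\cap gKg^{-1})/\Lambda$ is a cocompact lattice in $\mathbf G^2$. The space $X_K$ is a finite disjoint union of quotients $\Gamma_g\backslash\Omega^2$.

Call $K$ *small* if no nontrivial element of any $\Gamma_g$ moves a vertex of the product of the two buildings by a distance at most $2$ in each factor. The $\Gamma_g$ are then torsion free and act freely on $\Omega^2$. For any $K$, the offending elements are noncentral and fall into finitely many conjugacy classes. So $K$ becomes small after it is shrunk at any one finite place. From now on $K$ is small.

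**Lemma 3.1.** *The space $X_K$ is a smooth projective variety with ample canonical bundle. On each connected component, the $r^2$ classes $\xi_1^a\xi_2^b$ with $0\le a,b\le n$ are linearly independent.*

*Proof.* Let $\widehat\Omega$ be the semistable formal model of $\Omega$. Its relative dualizing sheaf $\omega$ is ample on each irreducible component of the special fibre [Mu], [Ku]. The quotient $\Gamma_g\backslash\widehat\Omega^2$ is flat and proper. Its special fibre is reduced, with components $E\times E'$, where $E$ and $E'$ are components for $\widehat\Omega$. Hence $\omega\boxtimes\omega$ is ample and the quotient is projective.

Computing on the special fibre, we find that $\deg(\xi_1^a\xi_2^{2n-a})$ is zero for $a\ne n$ and positive for $a=n$. Pairing $\xi_1^a\xi_2^b$ with $\xi_1^{n-a}\xi_2^{n-b}$ proves the independence. ∎

The group $G(\mathbb A_f)$ acts on the tower $(X_K)_K$ by right translation, and on $\varinjlim_K H^*(X_K)$ by pullback. The $K$-invariants of the limit are $H^*(X_K)$. A compactly supported bi-$K$-invariant function $f$ acts there by $T_f=\sum_{y\in G(\mathbb A_f)/K}f(y)\,y$.

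### 3.2. Moduli interpretation

Let $B$ be a division algebra over $F$ with the invariants of $D$ away from $\infty$, and with invariants $1/r$ and $-1/r$ at the two places above $\infty$. Thus $B^\times(\mathbb A_f)\cong G(\mathbb A_f)$.

Let $\mathrm{Sht}_K$ be Lafforgue's stack of rank one shtukas for a maximal order of $B$, with level $K$, divided by the powers of a uniformizer $a$ at $\infty_1$. The zero and the pole map it to $C^\circ\times C^\circ$, where $C^\circ$ is a suitable open part of the curve of $F$. We use two known results.

**(S1)** ([La97, Ch. I and IV], [Lau04], [Lau07, Thm. A].) Suppose that $\sum_w[m\cdot\mathrm{inv}_wB]>1$ for $0<m<r$, where $[\ ]$ is the representative in $[0,1)$. Then $\mathrm{Sht}_K$ is smooth and proper over $C^\circ\times C^\circ$. As a virtual local system with Hecke action, the alternating sum of its cohomology sheaves is
$$\sum_{\pi'}\pi'^{\,K_\infty K}\otimes(\sigma_{\pi'}\boxtimes\sigma_{\pi'}^\vee)(-n).$$
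Here $K_\infty\subset B_\infty^\times$ is the maximal compact subgroup, and $\pi'$ runs over the automorphic representations of $B^\times(\mathbb A)/a^{\mathbb Z}$. The semisimple Galois representation $\sigma_{\pi'}$ matches $\pi'$ at almost all places. Other conventions interchange $\sigma_{\pi'}$ with its dual, which affects nothing below.

**(S2)** ([AH].) Take a shtuka over $\overline{\mathbb F}_q$ with legs at $\infty_1,\infty_2$. Let $Q$ be its group of self-quasi-isogenies, and $\mathcal M_1,\mathcal M_2$ the Rapoport–Zink spaces of its two local shtukas. Then $Q\backslash\mathcal M_1\times\mathcal M_2\times B^\times(\mathbb A_f)/K$ is Hecke-equivariantly isomorphic to the completion of the integral moduli stack along the isogeny class.

**Proposition 3.2.** *The tower $(X_K)_K$, with its Hecke action, has a model over $F$. As a module for the Hecke algebra and $\mathcal G_F$,*
$$H^*(X_K)^{\rm ss}\cong\bigoplus_\chi(\chi\circ\mathrm{Nr})\otimes W_\chi\ \oplus\ \bigoplus_{\pi\in\mathcal A}\pi_f^K\otimes\big(\sigma_\pi\otimes(\sigma_\pi^c)^\vee\big)(-n).$$
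*Here $\chi$ runs over the characters of $F^\times\backslash\mathbb A_{F,f}^\times/\mathrm{Nr}(K)$. There are $N_K$ of them, and $\dim W_\chi=r^2$. The second sum lies in degree $2n$.*

*Proof.* The two places above $\infty$ contribute $1$ to the sum in (S1). The other places contribute a positive amount, since $D$ is a division algebra. So (S1) applies.

Take the fibre of $\mathrm{Sht}_K$ at the $F$-point $(\mathrm{id},c)$ of $C^\circ\times C^\circ$. The group $B_\infty^\times$ acts on it through a finite quotient. Let $S_K$ be the coarse quotient space.

*Uniformization.* By Drinfeld's classification [LRS, App. A], there is a simple $\varphi$-space $W$ of dimension $r$ over $\overline{\mathbb F}_q$ with slopes $\pm1/r$ above $\infty$ and $0$ elsewhere, whose endomorphism algebra is central over $F$ and ramified only above $\infty$. A comparison of invariants shows that $B^{\rm op}$ embeds in $\mathrm{End}(W^r)$ with commutant $D$.

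At the zero, choose in $W^r$ the lattice of a special formal module. At the pole choose the dual of such a lattice, and elsewhere choose stable lattices. This gives a shtuka as in (S2) with $Q=D^\times$.

By Drinfeld's theorem (see [Ge]), each $\mathcal M_i$ has generic fibre $\Omega\times\mathbb Z$, and $B_{\infty_i}^\times$ acts by translating $\mathbb Z$. At the pole the identification passes through the dual, so $\gamma$ acts as $\gamma^{-1}$ in the opposite algebra. The involution identifies $D_{\infty_2}^{\rm op}$ with $D_{\infty_1}$. Hence $\gamma$ acts on the product by $(\gamma,\theta(\gamma))$. Exchanging the roles of $\infty_1$ and $\infty_2$ as zero and pole dualizes both projective spaces, so for one of the two choices this is the action defining $X_K$.

Thus (S2) embeds $X_K$ as an open subspace of the analytification of $S_{K,\mathbb C_\infty}$. As $X_K$ is proper, it is a union of connected components.

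*Cohomology.* The representations $\pi'$ contributing to $S_K$ are those that are trivial at $\infty_1$ and $\infty_2$. Their transfers $\Pi$ are trivial or Steinberg at each of these places [BHLS]. If one of the two components is trivial, $\Pi$ is a character by strong approximation. Otherwise $\Pi$ is also the transfer of some $\pi\in\mathcal A$, and $\pi_f\cong\pi'_f$.

By purity there is no cancellation between degrees in (S1), and the weights determine the degrees. This proves the formula for $S_K$, with
$$W_\chi=(\chi/\chi^c)\otimes\bigoplus_{0\le i,j\le n}\overline{\mathbb Q}_\ell(-i-j).$$
In particular, $\dim H^0(S_K)$ is the number of characters $\chi$. The functions $\chi\circ\mathrm{Nr}$ are already linearly independent on $X_K$. Therefore $X_K=S_{K,\mathbb C_\infty}$. ∎

### 3.3. An upper bound for Tate classes

**Lemma 3.3.** *Let $\pi\in\mathcal A$, put $\sigma=\sigma_\pi$, and let $\mathcal G'\subset\mathcal G_F$ be open. The trivial representation of $\mathcal G'$ occurs at most once in $\sigma\otimes(\sigma^c)^\vee$. If it occurs, then $\pi\in\mathcal A^{\rm bc}$.*

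*Proof.* We may shrink $\mathcal G'$ so that it is normal in $\mathcal G_k$. The restriction $\sigma|_{\mathcal G'}$ is semisimple, and its image contains a regular unipotent element. So it is irreducible, and the first claim follows from Schur's lemma.

Fix $s\in\mathcal G_k\setminus\mathcal G_F$. If the trivial representation occurs, there are an invertible matrix $A$ and a character $\chi$ of $\mathcal G_F/\mathcal G'$ with
$$\sigma(sgs^{-1})=\chi(g)A\sigma(g)A^{-1}\qquad(g\in\mathcal G_F).$$
Apply this identity twice. Taking $g\in\mathcal G'$ shows that $A^2$ is a scalar multiple of $\sigma(s^2)$. It follows that $\chi(g\cdot sgs^{-1})=1$ for all $g\in\mathcal G_F$, and that $A$ commutes with $\sigma(s^2)$. Taking $g=s^2$ in the displayed identity gives $\chi(s^2)=1$.

So $\chi$ is trivial on the image of the transfer map. As a character of the idele class group $C_F$, it is therefore trivial on $C_k$. The map $x\mapsto x/x^c$ embeds the compact group $C_F/C_k$ in $C_F$. Hence $\chi=\psi/\psi^c$ for some $\psi$ of finite order, and $\sigma\otimes\psi$ is $c$-invariant. ∎

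Put $\mathbb H_K=\bigoplus_jH^{2j}(X_K)(j)$. Proposition 3.2 and Lemma 3.3 give the following bound.

**Corollary 3.4.** *For every open $\mathcal G'\subset\mathcal G_F$, the multiplicity of the trivial representation of $\mathcal G'$ as a composition factor of $\mathbb H_K$ is at most*
$$t_K:=r^2N_K+\sum_{\pi\in\mathcal A^{\rm bc}}\dim\pi_f^K .$$

## 4. Intersections of Hirzebruch–Zagier cycles

### 4.1. Cycles and periods

For $h\in\mathcal H$ put $\Omega_h=\{(hz,z):z\in\Omega\}$. Then $\gamma\Omega_h=\Omega_{\gamma h\gamma^*}$ for $\gamma\in D^\times$.

Let $\Gamma_{h,g}\subset\Gamma_g$ be the image of $U_h(k)\cap gKg^{-1}$. The second projection identifies it with a cocompact lattice in $\mathbf G$, and $\Gamma_{h,g}\backslash\Omega$ is smooth and projective. The map
$$\Gamma_{h,g}\backslash\Omega\longrightarrow X_K,\qquad z\longmapsto[hz,z,g],$$
is algebraic by GAGA. We define $Z(h,g)$ as the pushforward of the fundamental cycle. The span of these cycles is stable under translation by $G(\mathbb A_f)$, and under pullback and pushforward in the tower.

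Fix a Haar measure on $\mathbf G$. It gives a measure on the compact space
$$\mathcal Q_K=D^\times\backslash\mathbf G^2\times G(\mathbb A_f)/K=\coprod\Gamma_g\backslash\mathbf G^2 .$$
For a smooth function $\phi$ on $\mathcal Q_K$, define
$$\mathcal P_{h,g}(\phi)=\int_{\Gamma_{h,g}\backslash\mathbf G}\phi(hx,x,g)\,dx .$$

Call $\tau\in\mathrm{GL}_r(k_\infty)$ *regular* if it has $r$ distinct eigenvalues. Call it *elliptic* if, in addition, $k_\infty[\tau]$ is a field.

Let $f_{\rm EP}$ be Kottwitz's Euler–Poincaré function on $\mathbf G$. It has the following properties ([Ko]; in characteristic $p$, [Lm, Ch. 5 and 8] and [LRS, §13]):

- $\int_{\mathbf G}f_{\rm EP}(x^{-1}\tau x)\,dx=1$ for elliptic $\tau$;
- its orbital integrals at the other regular elements vanish;
- $\operatorname{tr}\mathrm{St}(f_{\rm EP})=(-1)^n$.

Choose a compact open $J\subset\mathbf G$ under which $f_{\rm EP}$ is bi-invariant, and put $e_J=\mathbf 1_J/\mathrm{vol}(J)$. Let $V_K$ be the finite-dimensional space of $J^2$-invariant functions on $\mathcal Q_K$. For a compactly supported bi-$K$-invariant $f$, let $\rho(f)$ be the operator on $V_K$ given by right convolution with $f_{\rm EP}\otimes e_J\otimes f$, where $K$ has volume $1$.

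### 4.2. Transversal intersection

The next lemma is the form we need of the transversality computation in [ÜW, §7].

**Lemma 4.1.** *A regular element $\tau$ has $r$ fixed points on $\Omega$ if it is elliptic, and none otherwise. Its graph meets the diagonal transversally.*

*Proof.* The fixed points on $\mathbb P^{n}$ are the $r$ eigenlines. The smallest $k_\infty$-rational subspace containing an eigenline is $\tau$-stable. If $\tau$ is elliptic, this subspace is the whole space, so the eigenline lies in $\Omega$. Otherwise every eigenline lies in a proper rational subspace.

At the eigenline with eigenvalue $\lambda_i$, the differential of $\tau$ has eigenvalues $\lambda_j/\lambda_i$ for $j\ne i$. None of them equals $1$. ∎

### 4.3. The intersection formula

Fix $(h,g)$ and $(h',g')$, and write $\Gamma=\Gamma_{h,g}$ and $\Gamma'=\Gamma_{h',g'}$. For $\gamma\in D^\times$ put
$$\tau_\gamma=h^{-1}\gamma h'\gamma^* .$$
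We say that $f$ is *regular* for these data if $\tau_\gamma$ is regular whenever $f(g^{-1}\gamma g')\neq0$.

**Theorem 4.2.** *If $f$ is regular, then*
$$Z(h,g)\cdot T_fZ(h',g')\;=\;r\sum_{\gamma}f(g^{-1}\gamma g')\;=\;r\sum_\phi\mathcal P_{h,g}(\rho(f)\phi)\,\overline{\mathcal P_{h',g'}(\phi)} .$$
*Here $\gamma$ runs over the classes in $\Gamma\backslash(D^\times/\Lambda)/\Gamma'$ with $\tau_\gamma$ elliptic, and $\phi$ runs over an orthonormal basis of $V_K$.*

*Proof.* By linearity, assume $f=\mathbf 1_{KyK}$. Let $\Sigma$ be the set of $\gamma\in D^\times/\Lambda$ with $g^{-1}\gamma g'\in KyK$.

The stabilizer of $\gamma\in\Sigma$ in $\Gamma\times\Gamma'$ projects injectively to $\Gamma$. Its image $\Gamma^\gamma$ centralizes $\tau_\gamma$ in $\mathbf G$. If $\tau_\gamma$ is elliptic, this centralizer is compact. Then $\Gamma^\gamma$ is finite, hence trivial.

Consider the fibre product of the Hecke correspondence with the two parametrizing varieties. Its points are the triples $(\Gamma z,\Gamma'z',y'K)$ with $y'\in KyK$ and
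$$[hz,z,gy']=[h'z',z',g'].$$
The stabilizer in $D^\times$ of any point of $\Omega^2\times G(\mathbb A_f)/K$ is $\Lambda$. So these triples correspond to the $\Gamma\times\Gamma'$-orbits of triples $(\gamma,z,z')$ with $\gamma\in\Sigma$ and $\gamma(h'z',z')=(hz,z)$.

The last equation determines $z'$ and says that $\tau_\gamma z=z$. By Lemma 4.1 all these intersections are transversal, and their number is
$$\sum_{\gamma\in\Gamma\backslash\Sigma/\Gamma'}\#\big(\Gamma^\gamma\backslash\Omega^{\tau_\gamma}\big)=r\cdot\#\{\text{elliptic classes}\}.$$
This is the first equality.

The sum over $\phi$ is the integral of the kernel of $\rho(f)$ against the two periods. It therefore equals
$$\int_{\Gamma\backslash\mathbf G}\int_{\Gamma'\backslash\mathbf G}\sum_{\gamma\in\Sigma}f_{\rm EP}(x^{-1}h^{-1}\gamma h'x')\,e_J(x^{-1}\theta(\gamma)x')\,dx'\,dx .$$
This converges absolutely, because the domain is compact and the sum is locally finite.

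Unfold, and substitute $u=x^{-1}\theta(\gamma)x'$. The argument of $f_{\rm EP}$ becomes $x^{-1}\tau_\gamma xu$. Integrating over $u$ leaves
$$\sum_{\gamma\in\Gamma\backslash\Sigma/\Gamma'}\int_{\Gamma^\gamma\backslash\mathbf G}f_{\rm EP}(x^{-1}\tau_\gamma x)\,dx .$$
The elliptic terms equal $1$ and the others vanish. This gives the second equality. ∎

**Remark 4.3.** The element $\tau_\gamma$ is fixed by the involution $x\mapsto h^{-1}x^*h$, so its characteristic polynomial has coefficients in $k$. It is elliptic exactly when $k(\tau_\gamma)/k$ is separable of degree $r$ and imaginary. The middle term of Theorem 4.2 thus counts embeddings of imaginary fields, like the double coset count behind the class number relation of [ÜW].

## 5. Unitary periods

**Theorem 5.1.** *Let $\pi$ be an automorphic representation of $G(\mathbb A)$ whose transfer $\Pi$ is cuspidal, with $\Pi^c\cong\Pi$. Then there are $h\in\mathcal H$ and $\phi\in\pi$ with $\int_{[U_h]}\phi(u)\,du\ne0$.*

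At almost all places, $\theta$ is the inverse conjugate transpose up to an inner automorphism. Strong multiplicity one therefore gives an equality of spaces of functions
$$\{\phi\circ\theta:\phi\in\pi\}=\bar\pi.\tag{5.1}$$

### 5.1. Pseudo-Eisenstein series that vanish

Let $\tilde G=\mathrm{GL}_2(D)$, viewed as a $k$-group. Let $P=MN$ be its upper triangular parabolic subgroup, with $M=G\times G$, and put $w_0=\begin{pmatrix}0&1\\1&0\end{pmatrix}$.

Using an Iwasawa decomposition $g=\nu\,\mathrm{diag}(m_1,m_2)\,\kappa$, define $d:\tilde G(\mathbb A)\to\mathbb Z$ by
$$q^{-d(g)}=|\mathrm{Nr}\,m_1/\mathrm{Nr}\,m_2|_F .$$
Let $\mathcal I$ be the space of smooth functions $\varphi$ on $M(k)N(\mathbb A)\backslash\tilde G(\mathbb A)$ such that, for every $g$, the function
$$\varphi[g]:m\longmapsto\delta_P(m)^{-1/2}\varphi(mg)$$
lies in $\pi\otimes\pi$. For $|z|$ small, the intertwining operator $\mathcal M(z)$ on $\mathcal I$ is defined by
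$$\int_{N(\mathbb A)}\varphi(w_0\nu g)\,z^{d(w_0\nu g)}\,d\nu=(\mathcal M(z)\varphi)(g)\,z^{-d(g)} .$$
It is rational in $z$, has no pole on $|z|=1$, and satisfies $\mathcal M(z)\mathcal M(z^{-1})=1$ [MW, Ch. IV]. By Proposition A.1,
$$\mathcal M(1)=-1.\tag{5.2}$$

For a Laurent polynomial $\Phi=\sum_j\varphi_jz^j$ with coefficients in $\mathcal I$, put
$$f_\Phi(g)=\varphi_{-d(g)}(g)=\oint\Phi(z)(g)\,z^{d(g)}\frac{dz}{2\pi iz},\qquad E_\Phi(g)=\sum_{\gamma\in P(k)\backslash\tilde G(k)}f_\Phi(\gamma g).$$
The function $f_\Phi$ has compact support modulo $P(k)$ and the centre. Hence $\sum_\gamma|f_\Phi(\gamma g)|$ is bounded, and has compact support modulo $\tilde G(k)$ and the centre.

**Lemma 5.2.** *For every $\varphi\in\mathcal I$ there is a $\Phi$ with $E_\Phi=0$ and*
$$\Phi\equiv(1+z+\dots+z^{2r-1})\,\varphi\pmod{z^{2r}-1}.$$

*Proof.* Choose a polynomial $b(z)$ such that:

- $b(z)\mathcal M(z)\varphi$ is a Laurent polynomial;
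- $b(1)=r$;
- $b$ vanishes at the other $2r$-th roots of unity.

This is possible because $\mathcal M$ has no pole at $1$. Put
$$\Phi(z)=b(z)\varphi-b(z^{-1})\mathcal M(z^{-1})\varphi .$$
By (5.2), $\Phi(1)=2r\varphi$. Also $\Phi$ vanishes at the other $2r$-th roots of unity. This proves the congruence.

The functional equation gives $\mathcal M(z)\Phi(z)=-\Phi(z^{-1})$. So the constant term of $E_\Phi$ along $P$ is
$$f_\Phi(g)+\oint(\mathcal M(z)\Phi(z))(g)\,z^{-d(g)}\frac{dz}{2\pi iz}=0 .$$
By unfolding, $\langle E_\Phi,E_\Phi\rangle$ is the pairing of $f_\Phi$ with this constant term. Hence $E_\Phi=0$. ∎

### 5.2. Unfolding over a unitary group

Write $g^\dagger$ for the transpose of $g$ with $*$ applied to each entry. Let
$$\tilde U=\{g\in\tilde G:gw_0g^\dagger=w_0\}.$$
This is the unitary group of the form $xw_0y^\dagger$ on row vectors in $D^2$. The quotient $[\tilde U]=\tilde U(k)\backslash\tilde U(\mathbb A)$ has finite volume.

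The parabolic subgroup $P_U=P\cap\tilde U$ has Levi factor $\{\mathrm{diag}(m,\theta m)\}$. Its unipotent radical is $\{x\in D:x+x^*=0\}$, on which $m$ acts by $x\mapsto mxm^*$. Therefore, on $\mathrm{diag}(m,\theta m)$,
$$\delta_{P_U}=|\mathrm{Nr}\,m|_F^{\,r}=\delta_P^{1/2}.\tag{5.3}$$

For $\varphi\in\mathcal I$, let $a_j(\varphi)$ be the integral of $\varphi$ over the compact part of $P_U(k)\backslash\tilde U(\mathbb A)$ where $d=j$.

**Lemma 5.3.** *We have $a_{j+2r}=a_j$, and the functional $\sum_{j \bmod 2r}a_j$ is nonzero.*

*Proof.* Write $\tilde U(\mathbb A)=P_U(\mathbb A)K_U$ with $K_U$ compact and open. By (5.3), for suitable Haar measures, $a_j(\varphi)$ is the integral of $\varphi[\kappa](m,\theta m)$ over the pairs
$$(m,\kappa)\in G(k)\backslash G(\mathbb A)\times K_U\quad\text{with}\quad d(\mathrm{diag}(m,\theta m)\kappa)=j .$$

Let $t$ be an idele of $F$ with $|t|_F=q^{-1}$. Replacing $m$ by $tm$ increases $d$ by $2r$. It does not change the integrand, because the central character of $\pi$ is $c$-invariant. This proves the periodicity, and shows that
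$$\sum_{j\bmod 2r}a_j(\varphi)=\int_{K_U}\beta(\varphi[\kappa])\,d\kappa,\qquad\beta(\phi_1\otimes\phi_2)=\int_{t^{\mathbb Z}G(k)\backslash G(\mathbb A)}\phi_1(m)\phi_2(\theta m)\,dm .$$

By (5.1), $\beta\ne0$. Choose $\varphi$ with $\beta(\varphi[1])\ne0$. The function $\kappa\mapsto\beta(\varphi[\kappa])$ is locally constant on the compact space $P_U(\mathbb A)\backslash\tilde U(\mathbb A)$, which embeds in $P(\mathbb A)\backslash\tilde G(\mathbb A)$. Multiply $\varphi$ by the characteristic function of a small compact open neighbourhood of the base point of $P(\mathbb A)\backslash\tilde G(\mathbb A)$. The integral over $K_U$ then becomes a positive multiple of $\beta(\varphi[1])$. ∎

*Proof of Theorem 5.1.* Suppose that the period over $[U_h]$ vanishes on $\pi$ for every $h\in\mathcal H$.

We unfold $\int_{[\tilde U]}E_\Phi$ along the $\tilde U(k)$-orbits on $P(k)\backslash\tilde G(k)$, which is the set of $D$-lines in $D^2$. This is allowed because $\sum_\gamma|f_\Phi(\gamma g)|$ is bounded and $[\tilde U]$ has finite volume.

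The isotropic lines are $D(0,1)$ and the lines $D(1,x)$ with $x+x^*=0$. They form one orbit, with stabilizer $P_U(k)$. Its contribution is $\sum_ja_{-j}(\varphi_j)$.

Every other line is nondegenerate, since $D$ is a division algebra. Represent it by a matrix $\gamma$ whose second row spans the line and whose first row spans its orthogonal complement. Then $\gamma w_0\gamma^\dagger=\mathrm{diag}(h',h)$ with $h,h'\in\mathcal H$, and
$$P\cap\gamma\tilde U\gamma^{-1}=U_{h'}\times U_h\subset M .$$
The contribution of this orbit has the inner integral
$$\int_{[U_{h'}]\times[U_h]}f_\Phi(m\gamma g)\,dm .$$
On $U_{h'}(\mathbb A)\times U_h(\mathbb A)$ we have $d=0$ and $\delta_P=1$. So the integrand is the restriction of an element of $\pi\otimes\pi$, and the integral is zero by assumption.

Thus $\int_{[\tilde U]}E_\Phi=\sum_ja_{-j}(\varphi_j)$ for every $\Phi$. By periodicity, the right side depends only on $\Phi$ modulo $z^{2r}-1$. Lemma 5.2 now gives $\sum_{j\bmod 2r}a_j(\varphi)=0$ for every $\varphi\in\mathcal I$. This contradicts Lemma 5.3. ∎

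## 6. The Tate conjecture

Let $\mathcal Z\subset\varinjlim_KH^{2n}(X_K)(n)$ be the span of the Hirzebruch–Zagier cycles of all levels. It is a smooth representation of $G(\mathbb A_f)$. By pushforward, $\mathcal Z^K$ is spanned by the cycles of level $K$.

**Proposition 6.1.** *If $\pi\in\mathcal A^{\rm bc}$, then $\pi_f$ is a subquotient of $\mathcal Z$.*

*Proof. Step 1: a nonzero period.* Apply Theorem 5.1 to a suitable twist $\pi\otimes(\psi\circ\mathrm{Nr})$. We get $h\in\mathcal H$ such that $\phi\mapsto\int_{[U_h]}\phi\,\mu$ is nonzero on $\pi$, where $\mu$ is the restriction of $\psi\circ\mathrm{Nr}$ to $U_h(\mathbb A)$.

Choose a finite place $v$ of $k$, split in $F$, above which $D$, $\pi$ and $\psi$ are unramified. Let $\tilde g\in G(\mathbb A)$ have the component $(h_w,1)$ at $\infty$ and at $v$, in the notation of (2.1), and $1$ elsewhere. Let $g$ be its finite part. Put
$$\mathcal P(\phi)=\int_{[U_h]}\phi(u\tilde g)\,\mu(u)\,du .$$
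By (2.1), $\mathcal P$ transforms by a character under the diagonal copies of $\mathrm{GL}_r(k_\infty)$ and $\mathrm{GL}_r(k_v)$. Since $\mathrm{St}$ is self-dual and has no nontrivial self-twist, $\mu_\infty=1$.

Write $\pi_v=\pi_1\boxtimes\pi_2$. Then $\pi_2$ is an unramified twist of $\pi_1^\vee$. By Schur's lemma,
$$\mathcal P|_\pi=\beta_\infty\otimes\beta_v\otimes\mathcal P',\qquad\mathcal P'\neq0,\tag{6.1}$$
where $\beta_\infty$ and $\beta_v$ are the duality pairings on $\mathrm{St}\otimes\mathrm{St}$ and $\pi_1\otimes\pi_2$.

Let $I\subset\mathrm{GL}_r(k_v)$ be the standard Iwahori subgroup. Choose a small group $K=(I\times I)K^v$ such that $\mathcal P'$ is nonzero on $K^v$-fixed vectors and $\psi\circ\mathrm{Nr}$ is trivial on $K$. Let $u_i$ represent the finite set
$$U_h(k)\backslash U_h(\mathbb A_f)/(U_h(\mathbb A_f)\cap gKg^{-1}).$$
After rescaling the measure on $[U_h]$, we have $\mathcal P=\sum_i\mu(u_i)\mathcal P_{h,u_ig}$ on $V_K$.

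*Step 2: a regular Hecke operator.* Let $\varpi$ be a uniformizer at $v$, and let $\alpha=\mathrm{diag}(\varpi^{m_1},\dots,\varpi^{m_r})$ with $m_1>\dots>m_r$. In the Iwahori–Hecke algebra, $[I\alpha I]$ is invertible and $[I\alpha I]^e=[I\alpha^eI]$ for $e\geq1$. Some positive power of an invertible operator on $\pi_1^I\neq0$ has nonzero trace. Replacing $\alpha$ by a power, we may assume that
$$\operatorname{tr}\big([I\alpha I]\mid\pi_1^I\big)\ne0 .$$

If $y\in I\alpha I$, then $y^e$ has elementary divisors $\varpi^{em_i}$ for all $e\geq 1$. So the eigenvalues of $y$ have valuations $m_1,\dots,m_r$. In particular they are distinct.

Let $\mathbb T$ be the spherical Hecke algebra away from $\infty$, $v$, $\mathbf{Ram}$ and the level. By strong multiplicity one and finite-dimensionality, there is $t\in\mathbb T$ that acts on $V_K$ as the projection onto the $\pi$-part, and that maps $H^{2n}(X_K)$ into the generalized $\mathbb T$-eigenspace of $\pi$. Put
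$$f=\mathbf 1_{I\alpha I\times I}\otimes t .$$

Suppose that $f((u_ig)^{-1}\gamma u_jg)\ne0$. At $v$ we can write $u_ig=(h_wx_i,x_i)$ by (2.1). Then
$$\gamma=(h_wx_i\,y\,x_j^{-1}h_w^{-1},\ x_i\,y'\,x_j^{-1}),\qquad y\in I\alpha I,\quad y'\in I .$$
The $w$-component of $\tau_\gamma=h^{-1}\gamma h\gamma^*$ is therefore $x_i\,yy'^{-1}x_i^{-1}$, which has distinct eigenvalues. So $f$ is regular for every pair $(h,u_ig)$, $(h,u_jg)$.

*Step 3: a nonzero intersection number.* Put
$$Z=\sum_i\mu(u_i)Z(h,u_ig),\qquad \bar Z=\sum_i\overline{\mu(u_i)}Z(h,u_ig).$$
Let $\phi_0\in\pi\cap V_K$ be the vector with $\mathcal P(\phi)=\langle\phi,\phi_0\rangle$ for $\phi\in\pi\cap V_K$. Theorem 4.2 gives
$$Z\cdot T_f\bar Z=r\sum_\phi\mathcal P(\rho(f)\phi)\overline{\mathcal P(\phi)}=r\,\langle\rho(f)\phi_0,\phi_0\rangle .$$
By (6.1), $\phi_0$ is a nonzero tensor product of three vectors. Its factors at $\infty$ and $v$ are the canonical tensors $\sum e_i\otimes e_i^\vee$ for $\mathrm{St}^J$ and $\pi_1^I$. Hence $Z\cdot T_f\bar Z$ is a positive multiple of
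$$\operatorname{tr}\mathrm{St}(f_{\rm EP})\cdot\operatorname{tr}\big([I\alpha I]\mid\pi_1^I\big)\neq0 .$$

So $T_f\bar Z$ is a nonzero element of $\mathcal Z^K$ in the generalized $\mathbb T$-eigenspace of $\pi$. By Proposition 3.2 and strong multiplicity one, every composition factor of that eigenspace is $\pi_f^K$. Thus $\pi_f^K$ is a subquotient of $\mathcal Z^K$, and $\pi_f$ is a subquotient of $\mathcal Z$. ∎

*Proof of Theorem 1.1.* Let $K$ be any small subgroup. Let $\mathcal C\subset\mathbb H_K$ be the span of $\mathcal Z^K$ and the restrictions of the $\xi_1^a\xi_2^b$, $0\le a,b\le n$, to connected components.

By Lemma 3.1, the latter classes span a Hecke submodule of dimension $r^2N_K$. Its composition factors are characters, because $\xi_1$ and $\xi_2$ are $G(\mathbb A_f)$-invariant. Taking $K$-invariants is exact, so by Proposition 6.1 each nonzero $\pi_f^K$ with $\pi\in\mathcal A^{\rm bc}$ is a further composition factor of $\mathcal C$. Therefore
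$$\dim\mathcal C\ge t_K .$$

The span of cycle classes does not change under extension of algebraically closed fields. So $\mathcal C$ is spanned by classes of cycles over $\bar F$, and every sufficiently small open subgroup $\mathcal G'\subset\mathcal G_F$ acts trivially on it. By Corollary 3.4, $\dim\mathcal C=t_K$, and $\mathbb H_K/\mathcal C$ has no trivial composition factor for any such $\mathcal G'$.

It follows that every class fixed by an open subgroup of $\mathcal G_F$ lies in $\mathcal C$. This includes every algebraic class, which proves the first claim of (2).

If $L/F$ is finitely generated, the absolute Galois group of $L$ has open image in $\mathcal G_F$. A Tate class over $L$ is thus a combination of classes of cycles over $\bar L$. A $p$-power multiple of each such cycle is defined over a finite separable extension of $L$. Averaging over the Galois group proves (1) with coefficients in $\overline{\mathbb Q}_\ell$, and hence with coefficients in $\mathbb Q_\ell$.

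By Poincaré duality, $\mathcal C^\perp\cong(\mathbb H_K/\mathcal C)^\vee$. This has no trivial composition factor for $\mathcal G'$, so $\mathcal C\cap\mathcal C^\perp=0$. Hence numerical and homological equivalence agree.

The rank in (3) is therefore the dimension of the part of $\mathcal C$ in degree $2n$. That part accounts for $r$ monomials on each component and for all the factors $\pi_f^K$. This proves (3). ∎

## Appendix A. The sign of the intertwining operator

We keep the notation and hypotheses of Section 5. For split groups the following is due to Keys and Shahidi [KS]. We recall the argument and then pass to $D$.

**Proposition A.1.** *The operator $\mathcal M$ equals $-1$ at $z=1$.*

*Proof.* Write $z=q^{-s}$, and regard all operators as functions of $s$. We use the fact that, for inner forms of general linear groups over a local field of any characteristic, parabolic induction takes irreducible unitary representations to irreducible ones [BHLS].

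*The split group.* Let $\mathcal M'(s)$ be the corresponding operator for $\Pi\otimes\Pi$ on $\mathrm{GL}_{2r}$. By irreducibility, $\mathcal M'(0)$ is a scalar $\epsilon$.

For a large finite set of places $S$, and $\varphi$ unramified outside $S$, the Whittaker coefficient of the Eisenstein series $E(\varphi,s)$ is
$$\lambda_S(\varphi,s)\,/\,L^S(1+2s,\Pi\times\Pi^\vee)$$
([Sh]; for function fields, [Lo]). Here $\lambda_S$ is a product of local Jacquet integrals. It is entire, and $\lambda_S(\cdot,0)\neq0$. The functional equation of $E$ gives
$$\lambda_S(\varphi,s)=\frac{L^S(1+2s,\Pi\times\Pi^\vee)}{L^S(1-2s,\Pi\times\Pi^\vee)}\,\lambda_S(\mathcal M'(s)\varphi,-s).$$
As $\Pi$ is cuspidal, the $L$-function has a simple pole at $1$. So the quotient tends to $-1$ as $s\to0$, and $\epsilon=-1$.

*Comparison.* Up to positive constants coming from measures, $\mathcal M$ and $\mathcal M'$ have the same factor away from $\mathbf{Ram}$.

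For $w\in\mathbf{Ram}$, the leading Laurent coefficient of the local operator $\mathcal M_w(s)$ at $s=0$ is a nonzero endomorphism of an irreducible representation. It is thus a scalar $e_w\ne0$. Define $e'_w$ in the same way from $\mathcal M'_w$.

The involution $\vartheta(g)=w_0(g^\dagger)^{-1}w_0$ exchanges $\mathrm{GL}_2(D_w)$ and $\mathrm{GL}_2(D_{cw})$. It preserves $N$, fixes $w_0$, and sends $\mathrm{diag}(m_1,m_2)$ to $\mathrm{diag}(\theta m_2,\theta m_1)$. By (5.1), for real $s$ the antilinear map $\varphi\mapsto\overline{\varphi\circ\vartheta}$ identifies the induced representations at $w$ and $cw$. It carries $\mathcal M_w(s)$ to a positive multiple of $\mathcal M_{cw}(s)$. Hence $e_we_{cw}>0$.

The same argument for $M_r(F)$ with the conjugate transpose gives $e'_we'_{cw}>0$.

Since $c$ has no fixed point in $\mathbf{Ram}$, both $\prod e_w$ and $\prod e'_w$ are positive. So the value of $\mathcal M$ at $s=0$ is a scalar, and a positive multiple of $\epsilon=-1$. Its square is $1$, so it equals $-1$. ∎

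## References

[AH] E. Arasteh Rad, U. Hartl, *Uniformizing the moduli stacks of global G-shtukas*, IMRN (2021); arXiv:1302.6351.

[BHLS] A. I. Badulescu, G. Henniart, B. Lemaire, V. Sécherre, *Sur le dual unitaire de* $\mathrm{GL}_r(D)$, Amer. J. Math. 132 (2010).

[BR] A. I. Badulescu, Ph. Roche, *Global Jacquet–Langlands correspondence for division algebras in characteristic p*, IMRN (2017); arXiv:1302.5289.

[FLO] B. Feigon, E. Lapid, O. Offen, *On representations distinguished by unitary groups*, Publ. Math. IHÉS 115 (2012).

[Ge] A. Genestier, *Espaces symétriques de Drinfeld*, Astérisque 234 (1996).

[GH] J. Getz, H. Hahn, *Algebraic cycles and Tate classes on Hilbert modular varieties*, arXiv:1507.04422.

[GW] J.-W. Guo, F.-T. Wei, *On class number relations and intersections over function fields*, Doc. Math. 27 (2022).

[HLR] G. Harder, R. Langlands, M. Rapoport, *Algebraische Zyklen auf Hilbert-Blumenthal-Flächen*, J. reine angew. Math. 366 (1986).

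[HZ] F. Hirzebruch, D. Zagier, *Intersection numbers of curves on Hilbert modular surfaces and modular forms of Nebentypus*, Invent. Math. 36 (1976).

[Ja] H. Jacquet, *Kloosterman identities over a quadratic extension II*, Ann. Sci. ENS 38 (2005).

[JLR] H. Jacquet, E. Lapid, J. Rogawski, *Periods of automorphic forms*, J. Amer. Math. Soc. 12 (1999).

[Kl] C. Klingenberg, *Die Tate-Vermutungen für Hilbert-Blumenthal-Flächen*, Invent. Math. 89 (1987).

[Ko] R. Kottwitz, *Tamagawa numbers*, Ann. of Math. 127 (1988).

[KS] C. D. Keys, F. Shahidi, *Artin L-functions and normalization of intertwining operators*, Ann. Sci. ENS 21 (1988).

[Ku] A. Kurihara, *Construction of p-adic unit balls and the Hirzebruch proportionality*, Amer. J. Math. 102 (1980).

[La97] L. Lafforgue, *Chtoucas de Drinfeld et conjecture de Ramanujan–Petersson*, Astérisque 243 (1997).

[La02] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).

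[Lau04] E. Lau, *On generalised D-shtukas*, thesis, Bonn (2004).

[Lau07] E. Lau, *On degenerations of D-shtukas*, Duke Math. J. 140 (2007).

[Lm] G. Laumon, *Cohomology of Drinfeld modular varieties I*, Cambridge Univ. Press (1996).

[Lo] L. Lomelí, *The Langlands–Shahidi method over function fields*, arXiv preprint (2015).

[LR] E. Lapid, J. Rogawski, *Periods of Eisenstein series: the Galois case*, Duke Math. J. 120 (2003).

[LRS] G. Laumon, M. Rapoport, U. Stuhler, *D-elliptic sheaves and the Langlands correspondence*, Invent. Math. 113 (1993).

[MOY] N. Matringe, O. Offen, C. Yang, *Intertwining periods, L-functions and local-global principles for distinction of automorphic representations*, arXiv:2509.00441.

[MR] V. K. Murty, D. Ramakrishnan, *Period relations and the Tate conjecture for Hilbert modular surfaces*, Invent. Math. 89 (1987).

[Mu] G. Mustafin, *Nonarchimedean uniformization*, Math. USSR Sb. 34 (1978).

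[MW] C. Mœglin, J.-L. Waldspurger, *Spectral decomposition and Eisenstein series*, Cambridge Univ. Press (1995).

[Ra] D. Ramakrishnan, *Algebraic cycles on Hilbert modular fourfolds and poles of L-functions*, arXiv:math/0310162.

[Sh] F. Shahidi, *On certain L-functions*, Amer. J. Math. 103 (1981).

[ÜW] Ö. Ülkem, F.-T. Wei, *Intersections of Hecke correspondences on the modular varieties of D-elliptic sheaves*, arXiv preprint (January 2025).
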